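\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\tn}{\widetilde{\mathbf{n}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\allowdisplaybreaks[4]

\title[The optimal exponent for the scalar curvature equation]{The Optimal Exponent in the Interior Curvature Estimate for the Scalar Curvature Equation}
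\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider admissible solutions of $\sigma_2(\kappa)=1$ on $B_r\subset\R^n$, $n\ge3$, with $|Du|\le L$. We prove that the supremum of their curvatures at the center is $\exp\big((j_n\arctan L+o(1))/r\big)$ as $r\to0$. Here $j_n^2$ is the first Dirichlet eigenvalue of the unit ball of $\R^{n-1}$, so that $j_4=\pi$. The proof shows that the gradient of a degenerate limit of solutions can jump only along flat discs, and applies a three-point maximum principle around such a disc.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the size of the constant in the interior curvature estimate for the scalar curvature equation
\begin{equation}\label{eq:main}
\sigma_2(\kappa)=\sum_{i<j}\kappa_i\kappa_j=1 .
\end{equation}
Here $\kappa$ is the vector of principal curvatures of a graph $\Sigma=(x,u(x))$ over a ball $B_r\subset\R^n$. The graph is assumed to be admissible, that is, $\sigma_1(\kappa)>0$ and $\sigma_2(\kappa)>0$.

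For $n=4$, Fan and Shankar \cite{FS} bounded $|\kappa(0)|$ by an implicit constant depending on $\|u\|_{C^1}$ and on the modulus of continuity of $Du$. Qiu and Yan \cite{QY} then removed the modulus of continuity and the restriction on the dimension. Both theorems are stated on a ball of fixed size. The equation is not scale invariant: a solution on $B_r$ rescales to a solution of $\sigma_2(\kappa)=r^2$ on $B_1$. No curvature estimate survives at $r=0$, since every convex function of one variable satisfies $\sigma_2(\kappa)=0$. This raises a quantitative question.

\begin{problem}\label{prob}
Let $\mathcal K_n(r,L)$ be the supremum of $|\kappa(0)|$ over all smooth admissible solutions of \eqref{eq:main} on $B_r\subset\R^n$ with $|Du|\le L$. How fast does $\mathcal K_n(r,L)$ grow as $r\to0$?
\end{problem}

We show that the growth is exponential in $1/r$, and we find the exponent for every $n\ge3$ and every $L$. Let $j_n>0$ be the square root of the first Dirichlet eigenvalue of the unit ball of $\R^{n-1}$. It is the first positive zero of the Bessel function $J_{(n-3)/2}$.

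\begin{theorem}\label{thm:upper}
Let $n\ge3$, $L>0$ and $b>j_n$. If $u$ is a smooth admissible solution of \eqref{eq:main} on $B_r\subset\R^n$ with $|Du|\le L$, then
\begin{equation}\label{eq:upper}
|\kappa(0)|\le C(n,L,b)\,\exp\Big(\frac{b\arctan L}{r}\Big).
\end{equation}
\end{theorem}

The estimate fails for every $b<j_n$.

\begin{theorem}[Optimality]\label{thm:sharp}
For every $n\ge3$ and $L>0$,
\[
\lim_{r\to0}\,r\log\mathcal K_n(r,L)=j_n\arctan L .
\]
In particular, the limit equals $\pi\arctan L$ in dimension four.
\end{theorem}

\begin{remark}
For fixed $r$, Theorem \ref{thm:upper} contains the curvature estimates of \cite{FS,QY}, and its proof does not use them. The limit in Theorem \ref{thm:sharp} is less than $j_n\pi/2$ for all $L$. The prefactor $C(n,L,b)$ comes from a compactness argument. We do not determine its dependence on $L$, nor whether \eqref{eq:upper} holds at $b=j_n$.
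\end{remark}

We recall some earlier work. For $n=2$ the interior estimate is due to Heinz \cite{He}. For $\sigma_k$ with $k\ge3$ it is false, by Urbas's extension \cite{Ur} of Pogorelov's example. For $\sigma_2(D^2u)=1$ it was proved by Warren and Yuan \cite{WY} when $n=3$, by Shankar and Yuan \cite{SY} when $n=4$, and by Li and Wu \cite{LW} in all dimensions. Hung, Liu and Trudinger \cite{HLT} gave another proof by a three-point maximum principle, with a constant that is exponential in the square of the Lipschitz norm. For \eqref{eq:main}, the papers \cite{FS,QY} were preceded by Guan and Qiu \cite{GQ} for convex solutions and by Qiu \cite{Qi} for $n=3$. A model for Problem \ref{prob} is the gradient estimate for minimal graphs in two variables, whose optimal exponent was found by Finn \cite{Fi}.

We now describe the proof. After rescaling, we study $\sigma_2(\kappa)=\eps^2$ on $B_1$ as $\eps\to0$. The extremal solutions resemble the wedge $L|x_1|$ with a slightly rounded edge. Let $\theta$ be the angle of the normal. To leading order, the radius of curvature $\varrho(x',\theta)$ of the edge satisfies
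\[
\Delta_{x'}\varrho+\eps^2\varrho_{\theta\theta}=0\qquad\text{for } |x'|<1,\ |\theta|<\arctan L .
\]
Positive solutions can decay in $\theta$ at the rate $j_n/\eps$, which explains the exponent. Three steps make this picture rigorous.

First, we prove a quantitative form of the Fan--Shankar estimate in all dimensions. If $Du$ oscillates by at most $\omega$ at distance $\delta$, then the curvature is at most $\delta^{-1}\exp(C\sqrt\omega/\eps)$, up to lower order factors. As in \cite{LW,QY}, we compare $u$ with a solution of smaller scalar curvature and use a Pogorelov estimate of Chou--Wang type \cite{CW}. We penalize the comparison problem, so that the two graphs stay within distance $\delta$. We then bound their separation from below by a De Giorgi iteration, based on an isoperimetric inequality for the measure $H\,dx$.

Second, we describe the limits of solutions as $\eps\to0$. At every point such a limit has a tangent plane or a tangent wedge. Through each point of the second kind there passes a flat $(n-1)$-disc of such points, which extends to the boundary of the cylinder $B_1\times\R$.

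Third, we apply a three-point maximum principle near this disc, with a power of its first eigenfunction as the cutoff. This shows that the oscillation of $Du$ at distance $\exp(-b\arctan L/\eps)$ tends to zero. The use of three points follows \cite{HLT}, and reflected variations appear there and in \cite{AC}. The logarithmic profile is related to Caffarelli's barrier in the plane \cite{Ca}. The same three-point inequality also yields the flatness of the discs.

\bigskip
\noindent{\bf Organization.} Section \ref{s:pre} fixes notation. Section \ref{s:pog} contains the Pogorelov estimate, and Section \ref{s:grad} the gradient estimates and the tangent wedges. Section \ref{s:mod} bounds the curvature by a modulus of continuity of the gradient. The three-point inequality is proved in Section \ref{s:three}, and the flat discs are constructed in Section \ref{s:flat}. Theorems \ref{thm:upper} and \ref{thm:sharp} are proved in Sections \ref{s:proof} and \ref{s:sharp}.

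\section{Preliminaries}\label{s:pre}

Let $X=(x,u(x))$, $W=\sqrt{1+|Du|^2}$, $w=1/W$ and $\nu=w(Du,-1)$, and let $E$ be the upward vertical unit vector. We identify tangent vectors of $\Sigma$ with their projections to $\R^n$. The metric is then $|\xi|^2+(Du\cdot\xi)^2$, the second fundamental form is $A=(h_{ij})=wD^2u$, and $H=\tr A=\dv(wDu)$. We write $\nabla$ for the connection of $\Sigma$. The Newton tensor $F=HI-A$ is divergence free. We put
\[
\Delta_F\phi=F^{ij}\phi_{ij},\qquad |\xi|_F^2=F(\xi,\xi),\qquad Q=\tr(FA^2).
\]

\begin{lemma}\label{lem:alg}
Let $A$ be admissible. For every unit vector $e$,
\begin{equation}\label{eq:key}
|A-He\otimes e|^2+2\sigma_2=2H\,F(e,e).
\end{equation}
Moreover $|A|\le H$, $\sigma_2/H\le F\le2H$ and $Q\ge\sigma_2H/n$. If $\kappa_1\ge\dots\ge\kappa_n$, then $F^{ii}\ge H/4$ for $i\ge2$. If $B$ is also admissible, then $\tr(FB)\ge0$.
\end{lemma}

\begin{proof}
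The identity $2\sigma_2=H^2-|A|^2$ gives $|A|\le H$ and \eqref{eq:key}. The bounds for $F$ and $Q$ follow, since $|A|^2\ge H^2/n$. For $i\ge2$ we have $\kappa_i\le H/\sqrt2$. Finally, $\tr(FB)=H\tr B-\langle A,B\rangle\ge0$.
\end{proof}

We use the following standard identities, in which $\psi$ is a function on $\R^{n+1}$:
\begin{equation}\label{eq:w}
\begin{gathered}
\nabla w=-AE^\top,\qquad \Delta_Fw=-Qw-\langle\nabla\sigma_2,E\rangle,\\
\Delta_F\psi=F^{ij}D^2\psi(e_i,e_j)-2\sigma_2\,\psi_\nu .
\end{gathered}
\end{equation}
The linearization of $u\mapsto\sigma_2(\kappa)$ is
\begin{equation}\label{eq:lin}
\cL h=w^{-1}\dv_\Sigma(w^2F\nabla h)=w\Delta_Fh+2F(\nabla w,\nabla h).
\end{equation}
In particular $\cL(\partial_{x_i}u)=\partial_{x_i}\sigma_2$. If $\sigma_2$ is constant, then by \cite{CY} (see also \cite[Section 3]{FS})
\begin{equation}\label{eq:CY}
\Delta_FH=|\nabla A|^2-|\nabla H|^2+2\sigma_2|A|^2-QH .
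\end{equation}

From now on, an \emph{$\eps$-solution} is a smooth admissible solution of
\[
\sigma_2(\kappa)=\eps^2,\qquad 0<\eps\le1 .
\]
We need the following special case of the existence theory of Ivochkina \cite{Iv} and Ivochkina--Lin--Trudinger \cite{ILT}.

\begin{theorem}\label{thm:dir}
Let $n\ge3$, and let $\Psi(x,z)$ be smooth on $\overline{B_R}\times\R$, with $\Psi_z\ge0$ and $0<\Psi<\frac{n-2}{n}\binom{n-1}{2}R^{-2}$. Suppose that the equation $\sigma_2(\kappa[v])=\Psi(x,v)$ has an admissible subsolution in $C^\infty(\overline{B_R})$. Then for all smooth boundary values it has a unique admissible solution in $C^\infty(\overline{B_R})$.
\end{theorem}

\section{Almost Jacobi inequality and Pogorelov estimate}\label{s:pog}

In this section $u$ is an $\eps$-solution on $B_1$ with $|Du|\le L$, and $c,C$ depend only on $n$ and $L$. The case distinction in the next proof goes back to \cite{CW,SUW}.

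\begin{proposition}\label{prop:jac}
Let $a=\frac12(1+L^2)^{-1/2}$ and $G=\log H-\log(w-a)$. Then
\[
\Delta_FG\ge cQ+\frac13|\nabla G|_F^2-C\frac{Q}{H^2}|\nabla G|^2 .
\]
\end{proposition}

\begin{proof}
Diagonalize $A$ at a point, with $\kappa_1\ge\dots\ge\kappa_n$. Write $G=\phi+\psi$, where $\phi=\log H$, and set
\[
Q_i=h_{iii}^2+3\sum_{l\ne i}h_{lli}^2-H_i^2 .
\]
By \eqref{eq:w} and \eqref{eq:CY},
\begin{equation}\label{eq:jac1}
\Delta_FG\ge aQ+\sum_i\Big(\frac{Q_i}{H}-F^{ii}\phi_i^2+F^{ii}\psi_i^2\Big).
\end{equation}
Differentiating the equation gives $HH_i=\sum_l\kappa_lh_{lli}$. Hence $H_i^2\le\sum_lh_{lli}^2$ and $Q_i\ge0$.

Consider an index with $F^{ii}\le CQ/H^2$. We have $\psi_i^2-\phi_i^2=2G_i\psi_i-G_i^2$ and $|\psi_i|\le CH$. So the $i$-th summand in \eqref{eq:jac1} is at least
\[
\frac13F^{ii}G_i^2-\frac{a}{2n}Q-C\frac Q{H^2}G_i^2 .
\]
This applies to $i=1$, because $\kappa_1\ge H/n$. If $\sum_{l\ge2}\kappa_l^2\ge H^2/100$, then $Q\ge cH^3$, and it applies to all $i$.

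Otherwise, for $i\ge2$ we have $F^{ii}\le\frac{11}{10}H$, and the Cauchy--Schwarz inequality gives
\[
H_i^2\le\Big(\frac13+\frac1{100}\Big)\Big(3h_{11i}^2+\sum_{l\ge2}h_{lli}^2\Big)\le\Big(\frac13+\frac1{100}\Big)(Q_i+H_i^2).
\]
Thus $Q_i/H\ge\frac32F^{ii}\phi_i^2$, and the $i$-th summand is at least $F^{ii}(\frac12\phi_i^2+\psi_i^2)\ge\frac13F^{ii}G_i^2$.
\end{proof}

A two-surface Pogorelov estimate was introduced in \cite{QY}. We need a version in which the gap between the surfaces enters with its natural scaling.

\begin{proposition}\label{prop:pog}
Let $R\le1/4$ and $\delta_0\le LR$. Let $v\in C^\infty(\overline{B_R})$ be admissible, with $0<v-u\le\delta_0$ in $B_R$ and $v=u$ on $\partial B_R$. Then the mean curvature of $u$ satisfies
\[
H(0)\le\frac C{\delta_0}\Big(\frac{\delta_0}{v(0)-u(0)}\Big)^C .
\]
\end{proposition}

\begin{proof}
For $X=(x,u(x))$ and $Y=(y,v(y))$ put
\[
z=v(y)-u(x),\qquad \rho=z^2-4L^2|x-y|^2 ,
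\]
and consider the pairs with $z>0$ and $\rho>0$. For these, $2L|x-y|<z\le(v-u)(y)+L|x-y|$. Hence $y\notin\partial B_R$, $|x-y|\le R$ and $z\le2\delta_0$. So for $\beta\ge1$ the function $G(x)+\beta\log\rho$ has an interior maximum. We compute at this pair.

Stationarity in $y$ gives $Dv(y)=4L^2(y-x)/z$, so $|Dv(y)|\le2L$. Let $\nu'$, $W'$ and $B$ be the normal, the area factor and the second fundamental form at $Y$. The gradient of $\rho$, as a quadratic function of $Y-X$, is $-2zW'\nu'$.

Let $\cR$ be the rotation in the plane of $\nu$ and $\nu'$ that takes $\nu$ to $\nu'$. Its angle is at most $\pi-c$. Thus $|\cR\xi-\xi|\le C|\langle\nu',\xi\rangle|$ for $\xi\in T_X\Sigma$. Move $X$ and $Y$ along geodesics with velocities $\xi$ and $\cR\xi$. Then $\rho$ becomes a function of $X$, and
\[
\rho_\xi=2zW'\langle\nu',\xi\rangle,\qquad
\rho_{\xi\xi}\ge-C\langle\nu',\xi\rangle^2+2zW'\big(B(\cR\xi,\cR\xi)-\langle\nu,\nu'\rangle A(\xi,\xi)\big).
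\]
By Lemma \ref{lem:alg} and $z^2\ge\rho$,
\[
|\nabla\log\rho|\le\frac{Cz}\rho,\qquad \Delta_F\log\rho\ge-C|\nabla\log\rho|_F^2-\frac{C\eps^2z}\rho .
\]
Now use $\nabla G=-\beta\nabla\log\rho$, Proposition \ref{prop:jac} and $\eps^2\le nQ/H$. For $\beta=\beta(n,L)$ large we obtain
\[
0\ge cQ-CQ\Big(\frac{z}{H\rho}\Big)^2-CQ\frac z{H\rho}.
\]
Therefore $H\rho\le Cz$, and $H\rho^\beta\le C\delta_0^{2\beta-1}$ at the maximum. Comparison with the pair $x=y=0$ proves the proposition.
\end{proof}

\section{Gradient estimates and tangent wedges}\label{s:grad}

\subsection{Gradient estimates}
Both lemmas below follow Korevaar's method \cite{Ko}, and rest on one observation. If $A\zeta=-\lambda\nabla\psi$ with $\lambda>0$, then $F(\nabla\psi,\zeta)=H\langle\nabla\psi,\zeta\rangle+\lambda|\nabla\psi|^2$. Since $0\le F\le2H$, in this case
\begin{equation}\label{eq:obs}
\langle\nabla\psi,\zeta\rangle\ge c,\quad|\zeta|\le C\qquad\Longrightarrow\qquad|\nabla\psi|_F^2\ge\frac{c^2}{2C^2}H .
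\end{equation}
In both lemmas, $v\in C^\infty(\overline{B_1})$ is admissible, $\sigma_2(\kappa[v])=f(x)\le1$, and the geometric quantities belong to the graph of $v$. Note that $f\le H$.

\begin{lemma}\label{lem:kor}
If $\osc v\le M$, and $Df\cdot Dv\ge0$ wherever $|Dv|\ge L$, then $|Dv(0)|\le C(n,M,L)$.
\end{lemma}

\begin{proof}
Let $\psi=\frac12-|x|^2+(X_{n+1}-v(0))/(2M)$ and $g=e^{\Lambda\psi}-1$. The function $Wg$ has a positive interior maximum. There $AE^\top=w\nabla\log W=-\lambda\nabla\psi$ with $\lambda>0$.

Suppose that $W$ is large at this point. Then $\langle\nabla\psi,E^\top\rangle\ge1/(4M)$, and $\langle\nabla f,E\rangle=w^2Df\cdot Dv\ge0$. By \eqref{eq:w}, $\Delta_F\log W\ge|\nabla\log W|_F^2=|\nabla\log g|_F^2$. Hence $\Delta_Fg\le0$, which means $\Lambda|\nabla\psi|_F^2\le-\Delta_F\psi\le CH$. For $\Lambda=\Lambda(n,M)$ large this contradicts \eqref{eq:obs}. So $Wg\le C$, and the lemma follows.
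\end{proof}

The second lemma says that an almost maximal slope is visible at unit distance. It resembles comparison with cones for the infinity Laplacian \cite{CEG}.

\begin{lemma}\label{lem:cone}
Given $L,\omega>0$, there is $\sigma=\sigma(n,L,\omega)>0$ with the following property. Let $|Dv|\le L$, $m\in\R^n$, $|m|\le L$ and $a=|Dv(0)-m|$. Assume that $Df\cdot(Dv-m)\ge0$ wherever $|Dv-m|\ge a-\omega$. If $|Dv-m|\le a+\sigma$ in $B_1$, then
\[
\max_{|y|\le1}\big(v(y)-v(0)-m\cdot y\big)\ge a-\omega .
\]
\end{lemma}

\begin{proof}
Suppose not. Then $a>\omega$. With $\theta=\omega/(8L)$, put
\[
\psi=X_{n+1}-v(0)-m\cdot x-\Big(a-\frac\omega2\Big)\big(\sqrt{|x|^2+\theta^2}-\theta\big).
\]
On the graph, $\psi(0)=0$, $|\psi|\le C$, and $\psi\le-\omega/4$ over $\partial B_1$. Consider
\[
P=\tfrac12|Dv-m|^2+\iota e^{\Lambda\psi}.
\]
We choose $\Lambda$ large, then $\iota$ small, and then $\sigma$ small. The last two choices make $P$ attain its maximum at an interior point where $|Dv-m|\ge a-\omega/4$.

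At this point the tangent vector $\zeta=Dv-m$ satisfies $A\zeta=-\lambda\nabla\psi$ with $\lambda>0$, and $\langle\nabla\psi,\zeta\rangle\ge3\omega^2/16$. So $|\nabla\psi|_F^2\ge cH$ by \eqref{eq:obs}. By \eqref{eq:lin}, and because $w$ is a smooth function of $Dv$,
\[
\cL P\ge c|\nabla w|_F^2+\iota\Lambda e^{\Lambda\psi}\big(w\Lambda|\nabla\psi|_F^2-CH-2|\nabla w|_F|\nabla\psi|_F\big).
\]
This is positive for $\Lambda$ large and $\iota$ small, a contradiction.
\end{proof}

\subsection{Tangent wedges}
\begin{definition}
A \emph{degenerating sequence} is a sequence of $\eps_k$-solutions $u_k$, with $\eps_k\to0$ and locally uniformly bounded gradients, that converges locally uniformly to a function $u$. Let $\cD(x)$ be the convex hull of all subsequential limits of $Du_k(x_k)$ with $x_k\to x$, and let $\ell(x)$ be its diameter. If $\ell(x)>0$, we call $x$ a \emph{crease point}.
\end{definition}

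The set $\cD(x)$ is compact. Each of its neighborhoods contains $Du_k(B_\varrho(x))$ for small $\varrho$ and all large $k$. In particular, $\cD$ and $\ell$ are upper semicontinuous.

\begin{proposition}\label{prop:wedge}
For every $x$, the set $\cD(x)$ is a point or a segment, and
\begin{equation}\label{eq:wedge}
u(x+y)=u(x)+\max_{p\in\cD(x)}p\cdot y+o(|y|).
\end{equation}
In particular, $\cD(x)$ is determined by $u$, and does not change when we pass to a subsequence.
\end{proposition}

\begin{proof}
Let $h(y)=\max_{p\in\cD(x)}p\cdot y$, and let $v$ be any subsequential limit of $(u(x+\varrho y)-u(x))/\varrho$ as $\varrho\to0$. Then $v\le h$, by the upper semicontinuity just noted.

Fix $m\in\R^n$. The maximum $a(m)$ of $|p-m|$ over $\cD(x)$ is attained at a limit of gradients $Du_k(x_k)$. For each $\omega>0$ and all small $\varrho$, Lemma \ref{lem:cone} applies, after rescaling, on $B_\varrho(x_k)$ for large $k$. This gives
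\[
\max_{|y|\le1}\big(v(y)-m\cdot y\big)\ge a(m).
\]
Take $m=-t\xi$ with $|\xi|=1$, and let $y_t$ be a maximizer. Since $a(m)\ge t+h(\xi)$, we get $v(y_t)\ge h(\xi)+t(1-\xi\cdot y_t)$. As $t\to\infty$, this forces $y_t\to\xi$ and $v(\xi)\ge h(\xi)$. This proves \eqref{eq:wedge}.

By a diagonal argument, $h$ is itself the limit of a degenerating sequence $\widetilde u_k$. Suppose that $\cD(x)$ contains a two-dimensional disc with center $p_0$, parallel to a plane $\Pi$. Let $q(y)=p_0\cdot y+M|y_\Pi|^2-|y|^2$, where $y_\Pi$ is the projection of $y$ to $\Pi$. For large $M$, the function $q$ is admissible near $0$ with $\sigma_2\ge1$. But $h-q$ has a strict local minimum at $0$, so $\widetilde u_k-q$ has a local minimum near $0$. There $\sigma_2(\kappa[\widetilde u_k])\ge1$, which is false for large $k$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $x_0$ be a crease point, and let $e$ be a unit vector parallel to $\cD(x_0)$.

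$(i)$ Let $x_i\to x_0$, $r_i\to0$ and $k_i\to\infty$. Then $(u_{k_i}(x_i+r_iy)-u_{k_i}(x_i))/r_i$ has a degenerating subsequence on $\R^n$. Its limit $v$ is the sum of a linear function and a convex function of $e\cdot y$, and $Dv\in\cD(x_0)$ almost everywhere.

$(ii)$ Let $x_i,y_i\to x_0$, and suppose that $(y_i-x_i)/|y_i-x_i|\to\xi$ with $\xi\cdot e\ne0$. Then
\[
\limsup_i\big(\ell(x_i)+\ell(y_i)\big)\le\ell(x_0).
\]
\end{lemma}

\begin{proof}
In $(i)$, upper semicontinuity gives $Dv\in\cD(x_0)$. So $v$ is a linear function plus a function of $e\cdot y$. The latter is convex, because $v$ has nonnegative mean curvature in the viscosity sense.

For $(ii)$, we may assume that the segments $\cD(x_i)$ and $\cD(y_i)$ converge. By the last assertion of Proposition \ref{prop:wedge}, the endpoints of each of them are limits of gradients along the full sequence $u_k$. Apply $(i)$ with $r_i=|y_i-x_i|$ and with $k_i$ growing fast. Then the two limit segments lie in the sets $\cD(0)$ and $\cD(\xi)$ of $v$. By \eqref{eq:wedge}, the lengths of these sets are the jumps of the derivative of a convex function at two different points. Their sum is at most $\ell(x_0)$.
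\end{proof}

\section{Curvature estimates under a modulus of continuity}\label{s:mod}

\begin{proposition}\label{prop:mod}
Let $n\ge3$, $R\le1/4$, $0<\delta\le R/4$ and $0<\omega\le2L$. Let $u$ be an $\eps$-solution on $B_1$ with $|Du|\le L$, and assume that
\[
|Du(x)-Du(y)|\le\omega\qquad\text{for } x,y\in B_R,\ |x-y|\le\delta .
\]
Then, with $C=C(n,L,R)$ and $C_\omega=C(n,L,R,\omega)$,
\[
H(0)\le\frac{C_\omega}{\delta\,\eps^{C}}\exp\Big(\frac{C\sqrt\omega}\eps\Big).
\]
\end{proposition}

The proof uses the following isoperimetric inequality.

\begin{lemma}\label{lem:iso}
On an admissible graph, every smooth compactly supported function $\zeta\ge0$ satisfies
\[
\Big(\int_{\{\zeta\ge1\}}H\,dx\Big)^{n-1}\le C(n)\Big(\int_\Sigma|\nabla\zeta|\Big)\Big(\int_\Sigma\sqrt H\,|\nabla\zeta|_F\Big)^{n-1}.
\]
\end{lemma}

\begin{proof}
Let $\Omega=\{\zeta>t\}$ for a regular value $t\in(0,1)$. Let $S\subset\Sigma$ be its boundary and $\bn$ the unit conormal. For $1\le k\le n$, let $T_k$ be the map of $\overline\Omega$ into $\R^n$ that replaces the coordinate $x_k$ by $\nu_k=w\,\partial_{x_k}u$. Its Jacobian is $\partial_{x_k}\nu_k$, and these Jacobians add up to $H$.

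The degree $N(y)=\deg(T_k,\Omega,y)$ is integer valued, and $\int N\,dy=\int_\Omega\partial_{x_k}\nu_k\,dx$. By Stokes' theorem, the total variation of $\partial_iN$ is at most $\int_S|\bigwedge_{l\ne i}dT_k^l|$. For $i=k$ this is at most $|S|$. For $i\ne k$ it is at most
\[
\int_S|\nabla^S\nu_k|\le\int_S|A-H\bn\otimes\bn|\le\int_S\sqrt{2HF(\bn,\bn)},
\]
by \eqref{eq:key}. Now use $|N|\le|N|^{n/(n-1)}$ and Gagliardo's inequality $(\int|N|^{n/(n-1)})^{n-1}\le\prod_i\int|\partial_iN|$. Summing over $k$, we find
\[
\Big(\int_\Omega H\,dx\Big)^{n-1}\le C|S|\Big(\int_S\sqrt{HF(\bn,\bn)}\Big)^{n-1}.
\]
Take $n$-th roots and integrate over $t\in(0,1)$. H\"older's inequality and the coarea formula finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mod}]
\emph{Step 1. Penalized comparison graphs.}
Let $\delta_0=c_\omega\delta$, where $c_\omega\le\min\{1,L\}$ is fixed in Step 2. Choose a smooth nondecreasing $\chi$ with $\frac14\le\chi\le2$ and $\chi(s)=1+s/2$ on $[-1,0]$. For $\lambda\in[0,1]$, Theorem \ref{thm:dir} solves
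\[
\sigma_2(\kappa[v_\lambda])=\eps^2\chi\Big(\frac{v_\lambda-u}{\delta_0}-\lambda\Big)\ \text{ in } B_R,\qquad v_\lambda=u\ \text{ on }\partial B_R,
\]
since $u$ is a subsolution. We have $v_0=u$, and $v_\lambda$ is smooth in $\lambda$ by the implicit function theorem. The function $h=\partial_\lambda v_\lambda$ vanishes on $\partial B_R$ and satisfies $\cL h=\eps^2\chi'\cdot(h/\delta_0-1)$. The maximum principle gives $0\le h\le\delta_0$. Hence the argument of $\chi$ lies in $[-1,0]$, and
\begin{equation}\label{eq:h}
\cL h=\frac{\eps^2}2\Big(\frac h{\delta_0}-1\Big),\qquad h>0\ \text{ in } B_R.
\end{equation}
Fix $\lambda$, and write $v=v_\lambda$ and $f(x)=\sigma_2(\kappa[v])$. Then
\[
0\le v-u\le\delta_0,\qquad \frac{\eps^2}2\le f\le\eps^2,\qquad Df=\frac{\eps^2}{2\delta_0}(Dv-Du).
\]
Lemma \ref{lem:kor}, rescaled, gives $|Dv|\le C$ in $B_{R/2}$. In Steps 2--4, the geometric quantities belong to the graph of $v$.

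\smallskip
\emph{Step 2. We have $|Dv-Du|\le3\omega$ in $B_{R/4}$.}
Fix $x_0\in B_{R/4}$ and $m=Du(x_0)$. Let $\sigma$ be given by Lemma \ref{lem:cone}, for the gradient bound of Step 1. Fix an integer $I$ with $I\sigma$ larger than the resulting bound for $|Dv-m|$. Put $\varrho=\delta/(I+1)$, and require $\delta_0<\omega\varrho$.

Suppose that $|Dv(x)-m|>3\omega$ and $B_\varrho(x)\subset B_\delta(x_0)$. On this ball $|Du-m|\le\omega$, so the sign condition of Lemma \ref{lem:cone} holds. Also
\[
v(x+y)-v(x)-m\cdot y\le\omega\varrho+\delta_0<2\omega\varrho\qquad\text{for }|y|\le\varrho .
\]
So $|Dv-m|$ exceeds its value at $x$ by more than $\sigma$ somewhere in $B_\varrho(x)$. If $|Dv(x_0)-m|>3\omega$, then $I$ repetitions give a contradiction.

Let $Z$ be the mollification of $Du/\sqrt{1+|Du|^2}$ at scale $\delta$. In $B_{R/4}$ we have $|wDv-Z|\le4\omega$ and $|DZ|\le C\omega/\delta$. Since $H=\dv(wDv)$, every nonnegative $\zeta\in C_c^\infty(B_{R/4})$ satisfies
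\begin{equation}\label{eq:poin}
\int H\zeta\,dx\le C\omega\int\Big(|D\zeta|+\frac\zeta\delta\Big)dx .
\end{equation}

\smallskip
\emph{Step 3. Level set inequalities.}
Let $q=\log(\delta_0/h)$. By \eqref{eq:h},
\[
\dv_\Sigma(w^2F\nabla q)\ge w^2|\nabla q|_F^2+\frac{w\eps^2}{4\delta_0}e^q\qquad\text{on }\{q>1\}.
\]
For $t\ge1$ and $0<d<\varrho\le R/4$, put
\[
V=V(t,\varrho)=\int_{B_\varrho\cap\{q>t\}}H\,dx .
\]
The divergence theorem gives $V\le C$. Test the last inequality with the square of a cutoff, multiplied by a nondecreasing function of $q$ that approximates the indicator of $\{q>t\}$. Since $F\le2H$, we get
\begin{equation}\label{eq:cac}
\int_{B_{\varrho-d/2}\cap\{q>t\}}\Big(|\nabla q|_F^2+\frac{\eps^2}{\delta_0}e^q\Big)dx\le\frac{CV}{d^2}.
\end{equation}

Let $N>0$ satisfy $e^t\ge N/\eps$. Let $\zeta$ be the product of a cutoff between $B_{\varrho-d}$ and $B_{\varrho-d/2}$ and a function of $q$ that rises from $0$ to $1$ on $[t,t+N]$ with slope at most $2/N$. Lemma \ref{lem:alg} gives $|\nabla q|\le C\eps^{-1}\sqrt H|\nabla q|_F$. So \eqref{eq:cac} and the Cauchy--Schwarz inequality yield
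\[
|\{\zeta>0\}|\le\frac{C\delta_0V}{\eps Nd^2},\qquad
\int|\nabla\zeta|\le\frac{CV}{\eps Nd^3},\qquad
\int\sqrt H|\nabla\zeta|_F\le\Big(1+\frac1N\Big)\frac{CV}d .
\]
Inserting these bounds in \eqref{eq:poin} and in Lemma \ref{lem:iso}, we obtain
\begin{align}
V(t+N,\varrho-d)&\le\frac{C\omega V}{\eps Nd^3},\label{eq:V1}\\
V(t+N,\varrho-d)^{n-1}&\le\Big(1+\frac1N\Big)^{n-1}\frac{CV^n}{\eps Nd^{n+2}}.\label{eq:V2}
\end{align}

\smallskip
\emph{Step 4. Iteration.}
Now fix $N=1+C_1\sqrt\omega/\eps$ and $t_0=1+\log(N/\eps)$, and set
\[
y_i=\frac1{\eps N}\,V\Big(t_0+(2-2^{-i})N,\ (1+2^{-i})\frac R{16}\Big).
\]
By \eqref{eq:V1}, $y_0\le C\omega/(\eps N)^2\le C/C_1^2$. By \eqref{eq:V2}, $y_{i+1}^{n-1}\le C^{i+1}y_i^n$. So $y_i\to0$ if $C_1=C_1(n,L,R)$ is large. Since $H>0$, this gives $q(0)\le t_0+2N$.

This bound holds for every $\lambda$. Hence $v_1(0)-u(0)\ge\delta_0e^{-t_0-2N}$, and Proposition \ref{prop:pog} completes the proof.
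\end{proof}

\section{A three-point inequality}\label{s:three}

Write $x=(x_1,x')$, and let $D'$ denote the gradient in $x'$. In this section we consider $\eps$-solutions on a convex set that satisfy
\begin{equation}\label{eq:cyl}
|\partial_1u|\le L+\tau,\qquad|D'u|\le\tau ,
\end{equation}
where $\tau$ is small. Fix $m_\pm\in\R^{n-1}$ with $|m_\pm|\le\tau$. A \emph{triple} consists of points
\[
x\quad\text{and}\quad y_\pm=x+s_\pm a_\pm,\qquad\text{where } a_\pm=(\pm1,v_\pm),\quad s_\pm=e^{t_\pm}.
\]
Its penalized slopes are
\[
\phi_\pm=\frac{u(y_\pm)-u(x)}{s_\pm}-\frac{\sqrt\tau}2|v_\pm|^2+m_\pm\cdot v_\pm .
\]
If $p$ is the mean of $Du$ on the segment $[x,y_\pm]$, then
\begin{equation}\label{eq:slope}
\phi_\pm\le\pm p_1+\frac{|p'+m_\pm|^2}{2\sqrt\tau}\le L+3\tau .
\end{equation}

Let $\chi(t)=2\log(2\cosh\frac t2)$, so that $\chi\ge|t|$ and $\chi'+\chi''\le1$. Given $\alpha>0$, $t_0\in\R$ and a smooth function $\psi(x')\ge0$, define
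\[
\Xi=\phi_++\phi_--\mu(t_+-t_-)^2-g,\qquad \mu=\tau^{1/4},
\]
where
\[
g=2\tan\Big(\alpha\,\chi\Big(\frac{t_++t_-}2-t_0\Big)+\alpha\,\psi(x')\Big).
\]
We only consider triples for which the argument of the tangent is less than $\pi/2$.

\begin{proposition}\label{prop:three}
Given $L,\omega,b>0$, there are $\tau_0,C>0$, depending only on $n,L,\omega,b$, with the following property. Let $\alpha\le\tau\le\tau_0$ and $\eps\le b\alpha$. Suppose that $\Xi$ has a local maximum at a triple where $\Xi\ge\omega$ and
\[
s_\pm^2\big(1+|D\psi|^2+|D^2\psi|\big)\le\alpha^2 .
\]
Then at $x'$,
\begin{equation}\label{eq:three}
\frac{\eps^2}{\alpha^2}+|D\psi|^2-\Delta\psi\le C\tau^{1/8}\big(1+|D\psi|^2+|D^2\psi|\big).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:slope}, $g$ and $\mu(t_+-t_-)^2$ are at most $2L+6\tau$. Put
\[
K=\alpha(1+|D\psi|^2+|D^2\psi|),\qquad\gamma=\alpha\Big(1+\frac{g^2}4\Big),
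\]
\[
\lambda_\pm=\pm2\mu(t_+-t_-)+\gamma\chi',\qquad q_\pm=Du(y_\pm)-Du(x).
\]
Then $\alpha\le\gamma\le C\alpha$, $|\lambda_\pm|\le C\sqrt\mu$ and $s_\pm^2K\le\alpha^3$. We omit the subscript $\pm$ in statements that hold for both signs, and $\sum$ denotes the sum over the two signs.

\smallskip
\emph{Step 1. First and second variations.}
Stationarity in $v$ gives $D'u(y)=\sqrt\tau\,v-m$, so $|v|\le2\sqrt\tau$. Stationarity in $t_\pm$ and under translations gives
\begin{equation}\label{eq:first}
\pm\partial_1u(y_\pm)=\phi_\pm+\lambda_\pm+O(\tau),\qquad\sum\frac qs=2\gamma D\psi .
\end{equation}

Move $x$ and $y_\pm$ along lines, with velocities $\xi$ and $\eta_\pm$. Then $\dot t=\pm(\eta-\xi)_1/s$, $\ddot t=-\dot t^2$, and by stationarity $\dot\phi=q\cdot\xi/s+\lambda\dot t$. Differentiating $s\phi$ twice, we find that $\ddot\Xi\le0$ reads
\begin{equation}\label{eq:second}
\begin{split}
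0\ge{}&\sum\Big\{\frac{D^2u(y)(\eta,\eta)-D^2u(x)(\xi,\xi)}s-\sqrt\tau\,|\dot v|^2-2\dot t\,\frac{q\cdot\xi}s-\lambda\dot t^2\Big\}\\
&-2\mu(\dot t_+-\dot t_-)^2-2\gamma\big(\chi''\dot t_*^2+D^2\psi(\xi',\xi')\big)-C\alpha^2\big(\dot t_*^2+|D\psi|^2|\xi|^2\big),
\end{split}
\end{equation}
where $\dot t_*=(\dot t_++\dot t_-)/2$.

First move only one of the points $y_\pm$. Then \eqref{eq:second} gives $D^2u(y)\le C/s$, and so $|D^2u(y)|\le C/s$ by admissibility. For $\eta\perp e_1$ it gives $D^2u(y)(\eta,\eta)\le\sqrt\tau|\eta|^2/s$. Since the mean curvature at $y$ is positive, these bounds and \eqref{eq:cyl} imply $sD^2u(y)(a,a)\ge-C\sqrt\tau$.

The choice $\eta=sa$ has $\dot t=1$ and $\dot v=0$, and now yields $\lambda_\pm\ge-3\mu$. As $\lambda_++\lambda_-=O(\alpha)$, we conclude that $|\lambda_\pm|\le4\mu$ and $|t_+-t_-|\le3$. Since $\phi_++\phi_-\ge g+\omega$, it follows from \eqref{eq:first} that
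\begin{equation}\label{eq:jump}
\partial_1u(y_+)-\partial_1u(y_-)\ge g+\frac\omega2,\qquad\pm q_\pm\cdot e_1\ge c .
\end{equation}
Also $|q_\pm'|\le2\tau$.

\smallskip
\emph{Step 2. Reflection.}
The metrics of $\Sigma$ at $x$ and $y$ agree on $P=\{\xi:q\cdot\xi=0\}$. Let $\bn$ and $\tn$ be the unit normals of $P$ in these two metrics, with positive first components. By \eqref{eq:jump}, $P$ is within $O(\tau)$ of $e_1^\perp$, and
\[
\bn=\frac{e_1}{W(x)}+O(\tau),\qquad\tn=\frac{e_1}{W(y)}+O(\tau).
\]
For $\xi=\xi_P+\xi_\bn\bn$ with $\xi_P\in P$, put $\cR\xi=\xi_P-\xi_\bn\tn$. This is an isometry between the two tangent spaces.

For $\eta=\cR\xi$ we have $\dot t=\mp\xi_\bn(\bn+\tn)_1/s$ and $|\dot v|\le C|\xi_\bn|/s$. By \eqref{eq:jump}, $-2\dot t\,q\cdot\xi/s\ge c\,\xi_\bn^2/s^2$. The other terms of \eqref{eq:second} that involve $\dot t$ or $\dot v$ have small coefficients. So all the terms involving $\dot t$ or $\dot v$ add up to at least $c\sum\xi_\bn^2/s^2$.

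Let $A,H,F$ be evaluated at $x$. For an expression that is quadratic in $\xi$, let $\bE$ denote its trace against $F/H$. Put $d^2=\bE\xi_\bn^2=F(\bn,\bn)/H$. Let $B$ and $\widetilde H$ be the second fundamental form and the mean curvature at $y$, and let $T=\tr_PB$. By \eqref{eq:key}, the tensors $A^\circ=A/H-\bn\otimes\bn$ and $B^\circ=B-\widetilde H\,\tn\otimes\tn$ satisfy
\begin{equation}\label{eq:circ}
|A^\circ|^2+\frac{2\eps^2}{H^2}=2d^2,\qquad|B^\circ|^2+2\eps^2=2\widetilde HT .
\end{equation}
In particular, $F/H$ differs from the orthogonal projection onto $P$ by $O(d)$, and
\[
\bE D^2u(x)(\xi,\xi)=\frac{2W(x)\eps^2}H\le C\eps d .
\]
Identifying the tangent spaces by $\cR$, we also have
\begin{equation}\label{eq:EB}
\bE B(\cR\xi,\cR\xi)=T+\widetilde Hd^2-\langle A^\circ,B^\circ\rangle\ge\big(T^{1/2}-\widetilde H^{1/2}d\big)^2 .
\end{equation}
The last square is at least $\theta T-2\theta\widetilde Hd^2$ for $0<\theta\le\frac12$, and $\widetilde H\le C/s$. Apply $\bE$ to \eqref{eq:second} with $\eta=\cR\xi$, and take $\theta$ small. Since $\eps^2\le C\alpha K$, we obtain
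\begin{equation}\label{eq:rough}
\frac Ts+\frac{d^2}{s^2}\le CK .
\end{equation}

\smallskip
\emph{Step 3. Dilation.}
From now on $W=W(y)$ and $h=s\widetilde H$. We have $a=\pm W\tn+O(\sqrt\tau)$. By \eqref{eq:circ} and \eqref{eq:rough}, $s^2|B^\circ|^2\le2h\,sT\le C\alpha^3$. Therefore
\begin{equation}\label{eq:aa}
sD^2u(y)(a,a)=\big(1+O(\sqrt\tau)\big)W^3h+O(\alpha^{3/2}).
\end{equation}
Take $\xi=0$ and $\eta_\pm=(1\mp\theta)s_\pm a_\pm$ in \eqref{eq:second}. For $\theta=0$, the bound $\chi'+\chi''\le1$ gives
\begin{equation}\label{eq:dil}
0\ge\sum sD^2u(y)(a,a)-2\gamma-C\alpha^2 .
\end{equation}
For $|\theta|\le1$ we get $2\theta(\lambda_+-\lambda_-)\le8\mu\theta^2+C\alpha$, and we choose $|\theta|=\sqrt{\alpha/\mu}$. Together with \eqref{eq:circ} and \eqref{eq:rough}, this proves
\begin{equation}\label{eq:fine}
h\le C\alpha,\qquad|\lambda|\le C\sqrt{\mu\alpha},\qquad|B^\circ|^2\le C\alpha K,\qquad d\le C\alpha^{3/2}.
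\end{equation}

\smallskip
\emph{Step 4. The combined variation.}
Let $\zeta=-D\psi\cdot\xi'$, $Z=\bE\zeta^2$ and $\rho=\eps/\alpha$. Then $Z+\rho^2\le CK/\alpha$. Apply $\bE$ to \eqref{eq:second} with
\[
\eta=\cR\xi+\zeta sa ,
\]
and add $\rho^2$ times \eqref{eq:dil}. We call a term negligible if it is $O(\tau^{1/8}K)$.

Compared with Step 2, $\dot t$ increases by $\zeta$, while $\dot v$ and $\dot t_+-\dot t_-$ do not change. The terms of Step 2 that are quadratic in $\xi_\bn$ absorb the term $D^2u(x)$, up to the negligible error $C\eps^2$. The cross terms in $\lambda\dot t^2$ and $\dot t_*^2$ are $O(\sqrt{\mu\alpha}\,\sqrt Z\,d/s)$, hence negligible. By \eqref{eq:first},
\[
-2\,\bE\Big(\zeta\sum\frac{q\cdot\xi}s\Big)=4\gamma Z .
\]
So, up to negligible errors, the terms that do not contain $D^2u(y_\pm)$ add up to at least
\begin{equation}\label{eq:rest}
4\gamma Z-2\gamma(Z+\rho^2)-2\gamma\,\bE D^2\psi(\xi',\xi').
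\end{equation}

For each sign, the terms that contain $D^2u(y)=WB$ are
\[
\frac Ws\,\bE B(\cR\xi,\cR\xi)+2W\,\bE\big(\zeta B(\cR\xi,a)\big)+(Z+\rho^2)\,sD^2u(y)(a,a).
\]
Let $\beta$ be the norm of $B(\tn,\cdot)$ restricted to $P$. By \eqref{eq:circ}, $T/s\ge(\eps^2+\beta^2)/h$. We estimate the three terms up to negligible errors, using \eqref{eq:rough} and \eqref{eq:fine}.

By \eqref{eq:EB}, the first is at least $W(\eps^2+\beta^2)/h$, because $d(\widetilde HT)^{1/2}/s\le C\sqrt\alpha\,K$. For the second, we have
\[
B(\cR\xi,a)=\pm WB(\xi_P,\tn)+O\Big(\frac hs|\xi_\bn|+\sqrt\tau\,|B^\circ||\xi|\Big),
\]
so it is at least $-2W^2\beta\sqrt Z$. By \eqref{eq:aa}, the third is $(Z+\rho^2)W^3h$. The sum of the three bounds is
\[
\frac Wh\big(\beta-Wh\sqrt Z\big)^2+\frac{W\eps^2}h+\rho^2W^3h\ge2\rho\eps W^2 .
\]

By \eqref{eq:jump}, $\sum W^2\ge2+g^2/2=2\gamma/\alpha$. So the two signs together contribute at least $4\gamma\rho^2$. Adding \eqref{eq:rest}, we find
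\[
2\gamma\big(\rho^2+Z-\bE D^2\psi(\xi',\xi')\big)\le C\tau^{1/8}K .
\]
Finally $\bE(\xi'\otimes\xi')=I+O(\tau+d)$, and \eqref{eq:three} follows.
\end{proof}

For a degenerating sequence that satisfies \eqref{eq:cyl}, define the upper semicontinuous function
\[
\Phi_m(x)=\sum_\pm\ \max_{p\in\cD(x)}\Big(\pm p_1+\frac{|p'+m_\pm|^2}{2\sqrt\tau}\Big).
\]
Note that $\Phi_m\le\ell+4\tau^{3/2}$.

\begin{corollary}\label{cor:three}
Let $\omega,b,\tau$ be as in Proposition \ref{prop:three}, and let $B'\subset\R^{n-1}$ be a ball. Let $u_k$ be a degenerating sequence satisfying \eqref{eq:cyl} near $[-\varrho,\varrho]\times\overline{B'}$, with $\Phi_m<\omega$ on $\{|x_1|=\varrho\}\times\overline{B'}$. Let $\psi\ge0$ be smooth in $B'$, tend to infinity at $\partial B'$, and satisfy $|D\psi|^2+|D^2\psi|=O(e^{2\psi})$.

Suppose that $u_k$ has a triple with $s_\pm=s_k$ and $|v_\pm|\le1$, such that the middle points converge in $(-\varrho,\varrho)\times B'$ and $\phi_++\phi_-\to S>\omega$. Let $\alpha_k\to0$ satisfy
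\[
\eps_k\le b\alpha_k,\qquad\limsup_k\alpha_k\log s_k<-\arctan(L+3\tau).
\]
Then for large $k$ there are $z_k\in(-\varrho,\varrho)\times B'$ such that \eqref{eq:three} holds at $z_k'$, with $\eps=\eps_k$ and $\alpha=\alpha_k$. Every limit point $z$ of $z_k$ satisfies $\Phi_m(z)\ge S$.
\end{corollary}

\begin{proof}
Take $t_0=\log s_k$. Maximize $\Xi$ over the compact set of triples with
\[
|x_1|\le\varrho,\qquad|v_\pm|\le1,\qquad g\le2L+6\tau,\qquad\mu(t_+-t_-)^2\le2L+6\tau .
\]
On this set $s_\pm e^\psi\le C_\tau s_k\exp(\arctan(L+3\tau)/\alpha_k)$, which is exponentially small in $1/\alpha_k$. So the hypothesis of Proposition \ref{prop:three} on $s_\pm$ holds for large $k$.

The given triples show that the maximum is at least $S-o(1)$. Let $z_k$ be the middle point of a maximizer. By \eqref{eq:slope}, $\Phi_m\ge S$ at each limit point of $z_k$. Hence the first constraint is not active for large $k$. The second is not active, because $v\cdot\partial_v\phi\le2\tau-\sqrt\tau<0$ when $|v|=1$. Where one of the last two is active, $\Xi\le0$. So Proposition \ref{prop:three} applies.
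\end{proof}

\section{Flatness of creases}\label{s:flat}

Let $u_k\to u$ be a degenerating sequence on $B_1$ with $|Du_k|\le L$. Let $x_0$ be a crease point and $X_0=(x_0,u(x_0))$. The vectors $(p,-1)$ with $p\in\cD(x_0)$ span a two-dimensional subspace of $\R^{n+1}$. We call its orthogonal complement $P_0$ the \emph{edge plane} at $x_0$.

\emph{Adapted coordinates} are orthonormal coordinates centered at $X_0$, in which $P_0$ is the $x'$-plane and the vertical axis points along the projection of $E$ to $P_0^\perp$. This rotation does not decrease $w$ for downward normals in $P_0^\perp$.

Consider a compact convex set of crease points with edge plane $P_0$. On a small convex neighborhood of it, and for large $k$, the gradients $Du_k$ lie close to the segment $\{p:|p|\le L,\ (p,-1)\perp P_0\}$. By the mean value theorem, the chords of the hypersurfaces there make a definite angle with the new vertical axis. So these pieces are graphs in adapted coordinates, and they again form a degenerating sequence. For any given $\tau$, they satisfy \eqref{eq:cyl} once the neighborhood is small enough. We keep the notation $u_k,\cD,\ell$ in the new coordinates.

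\begin{proposition}\label{prop:flat}
The set $(X_0+P_0)\cap(B_1\times\R)$ lies in the graph of $u$ and consists of crease points with edge plane $P_0$. In adapted coordinates, $\ell$ is constant on it.
\end{proposition}

\begin{proof}
\emph{Step 1. Choice of a neighborhood.}
In adapted coordinates, $\cD(0)$ is a segment of the first axis, of length $\ell_0>0$. Take $\omega=\ell_0/2$ and $b=1$. Fix $\tau\le\tau_0$ with $C\tau^{1/8}\le\frac12$ in \eqref{eq:three} and $4\tau^{3/2}<\ell_0/4$.

For small $\varrho$, \eqref{eq:cyl} holds near $U=[-\varrho,\varrho]\times\overline{B'_\varrho}$. By Lemma \ref{lem:two}$(ii)$ we may also assume the following.

(a) We have $\ell(x)<\ell_0/4$ for all $x\in U\setminus\{0\}$ with $|x'|\le|x_1|$.

(b) Each line $x'=\mathrm{const}$ contains at most one point of $U$ with $\ell\ge\ell_0$.

Put $M_m(x')=\max_{|x_1|\le\varrho}\Phi_m(x_1,x')$. By (a), $\Phi_m<\omega$ where $|x_1|=\varrho$, and
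\begin{equation}\label{eq:M0}
M_m(0)=\ell_0+\frac{|m_+|^2+|m_-|^2}{2\sqrt\tau}.
\end{equation}

\smallskip
\emph{Step 2. The function $M_m$ is constant on $B'_\varrho$.}
Let $x',z'\in B'_\varrho$, and suppose that $S=M_m(x')=\Phi_m(x)\ge\ell_0$. We claim that $M_m(z')\ge S$. Applying this claim twice, starting from the origin, proves Step 2.

By \eqref{eq:wedge}, there are triples for $u_k$ with middle point $x$, with $s_\pm=s_k\to0$ slowly, and with $\phi_++\phi_-\to S$. Let $\alpha_k=\max\{\eps_k,|\log s_k|^{-1/2}\}$, and
\[
\psi(y')=N\,\frac{|y'-z'|^2}{\varrho^2-|y'|^2}.
\]
The only critical point of $\psi$ is $z'$, and $|D^2\psi|=o(|D\psi|^2)$ at $\partial B'_\varrho$. Thus for large $N$, \eqref{eq:three} can hold only in a given small neighborhood of $z'$. Corollary \ref{cor:three} produces a point over the closure of this neighborhood where $\Phi_m\ge S$. The claim follows by upper semicontinuity.

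\smallskip
\emph{Step 3. Local flatness.}
Given $x'\in B'_\varrho$, let $z=z(x')$ be a point over $x'$ with $\Phi_0(z)=M_0(x')=\ell_0$. Let $p^\pm\in\cD(z)$ attain the two maxima in $\Phi_0(z)$. By Step 2 and \eqref{eq:M0}, the inequality $\Phi_m(z)\le M_m(x')$ gives
\[
(p^+)'\cdot m_++(p^-)'\cdot m_-\le0\qquad\text{for all } |m_\pm|\le\tau .
\]
Hence $(p^\pm)'=0$ and $p_1^+-p_1^-=\ell_0$. Since $\cD(z)$ is a segment, it lies on the first axis, and $\ell(z)=\Phi_0(z)=\ell_0$.

By (b) and the upper semicontinuity of $\ell$, the map $z(x')$ is continuous, and $z(0)=0$. Apply Lemma \ref{lem:two}$(ii)$ at $z(x')$, with one of the two sequences constant. It shows that every limiting secant direction of the image of $z$ is orthogonal to $e_1$. So the first component of $z$ has zero derivative everywhere, and $z(x')=(0,x')$. By \eqref{eq:wedge}, $u(0,x')$ has zero derivative as well. This proves the proposition near $X_0$.

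\smallskip
\emph{Step 4. Continuation.}
Consider the points of $(X_0+P_0)\cap(B_1\times\R)$ that are crease points of the graph, with edge plane $P_0$ and adapted length $\ell_0$. By Step 3 they form a relatively open set. A limit of such points is a crease point with edge plane $P_0$, by upper semicontinuity and Proposition \ref{prop:wedge}. Step 3, applied at the limit point, shows that its length is $\ell_0$ too. So the set is also relatively closed, and the proposition follows.
\end{proof}

\section{Proof of curvature estimates}\label{s:proof}

\begin{proposition}\label{prop:scale}
Let $b>j_n$, and let $R\le1/4$ satisfy $j_n/(1-2R)<b$. Let $u_k$ be a degenerating sequence on $B_1$ with $|Du_k|\le L$, and put $\delta_k=\exp(-b\arctan L/\eps_k)$. Then
\[
\sup\big\{|Du_k(x)-Du_k(y)|:x,y\in B_R,\ |x-y|\le\delta_k\big\}\to0 .
\]
\end{proposition}

\begin{proof}
Suppose not. Along a subsequence, there are pairs of points at distance at most $\delta_k$ whose gradients differ by a fixed amount, and which converge to some $x_0\in\overline{B_R}$. Then $x_0$ is a crease point, and we pass to adapted coordinates. Let $B'\subset\R^{n-1}$ be the ball of radius $1-2R$ about the origin. By Proposition \ref{prop:flat}, these coordinates are valid near $\{0\}\times\overline{B'}$, and $\ell$ is constant on this disc.

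\smallskip
\emph{Step 1. An initial triple.}
Blow up at the given pairs, at scale $\delta_k$. By Lemma \ref{lem:two}$(i)$, a subsequence converges to a convex function of $x_1$. This function is not affine, since otherwise the gradients would converge locally uniformly, by Proposition \ref{prop:wedge}. So one of its second differences is positive. This gives triples for $u_k$ with $v_\pm=0$, with middle points tending to $0$, with $s_\pm=s_k$ a fixed multiple of $\delta_k$, and with $\phi_++\phi_-\to S>0$. We take $\omega=S/2$ and $m_\pm=0$.

\smallskip
\emph{Step 2. The cutoff.}
Let $j=j_n/(1-2R)$, and fix $b_1\in(j,b)$. Let $\eta>0$ solve $\Delta\eta=-j^2\eta$ in $B'$, with $\eta=0$ on $\partial B'$ and $\max\eta=1$. Choose $\theta>0$ with $(1+\theta)j^2<b_1^2$, and put
\[
\psi=-(1+\theta)\log\eta,\qquad\alpha_k=\eps_k/b_1 .
\]
Since $D\eta\ne0$ on $\partial B'$, there is $c>0$ such that
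\begin{equation}\label{eq:eig}
\begin{split}
b_1^2+|D\psi|^2-\Delta\psi&=b_1^2-(1+\theta)j^2+\theta(1+\theta)|D\log\eta|^2\\
&\ge c\,(1+|D\psi|^2+|D^2\psi|)\qquad\text{in } B'.
\end{split}
\end{equation}

\smallskip
\emph{Step 3. Conclusion.}
Fix $\tau$ so small that $\tau\le\tau_0$, $C\tau^{1/8}<c$, $4\tau^{3/2}<\omega/2$ and
\[
\lim_k\alpha_k\log s_k=-\frac b{b_1}\arctan L<-\arctan(L+3\tau).
\]
As $\ell$ is constant on the disc, Lemma \ref{lem:two}$(ii)$ shows that $\ell(\pm\varrho,x')\to0$ as $\varrho\to0$, uniformly for $x'\in\overline{B'}$. So for small $\varrho$ we have \eqref{eq:cyl} near $[-\varrho,\varrho]\times\overline{B'}$, and $\Phi_0<\omega$ where $|x_1|=\varrho$. Corollary \ref{cor:three} now gives a point where \eqref{eq:three} holds with $\eps/\alpha=b_1$. This contradicts \eqref{eq:eig}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\eps=\min\{r,1\}$. The function $u(\eps x)/\eps$ is an $\eps$-solution on $B_1$ with the same gradient bound, and its curvatures are $\eps\kappa$. Proposition \ref{prop:mod}, with $\omega=2L$, $R=1/4$ and $\delta=1/16$, gives
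\begin{equation}\label{eq:crude}
|\kappa(0)|\le C(n,L)\,e^{C(n,L)/\eps}.
\end{equation}

Now take any sequence of solutions on balls $B_{r_k}$ with $r_k\to0$ and gradients bounded by $L$. After rescaling, subtracting constants and passing to a subsequence, we obtain a degenerating sequence with $\eps_k=r_k$. Fix $b'>j_n$, and choose $R$ for $b'$ as in Proposition \ref{prop:scale}. For each $\omega\in(0,2L]$ and all large $k$, Proposition \ref{prop:mod} applies with $\delta=\exp(-b'\arctan L/r_k)$. Hence the curvatures $\kappa^{(k)}$ of the original solutions satisfy
\[
\limsup_k\,r_k\log|\kappa^{(k)}(0)|\le b'\arctan L+C(n,L,R)\sqrt\omega .
\]
Let $\omega\to0$ and then $b'\to j_n$. This proves
\begin{equation}\label{eq:limsup}
\limsup_{r\to0}\,r\log\mathcal K_n(r,L)\le j_n\arctan L .
\end{equation}
So \eqref{eq:upper} holds for $r\le r_0(n,L,b)$. For $r\ge r_0$ it follows from \eqref{eq:crude}.
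\end{proof}

\section{Optimality of the exponent}\label{s:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By \eqref{eq:limsup}, only the lower bound remains. Fix $0<L_1<L_2<L$, $0<b<b_1<j_n$ and $0<\varrho<1/4$. The constants below may depend on these numbers, but not on $\eps$. Let $\eps$ be small, and put $\delta=\exp(-b\arctan L_1/\eps)$.

\smallskip
\emph{Step 1. A solution close to a wedge.}
For a large fixed $M$, the functions $\pm L_2x_1+M\eps(|x|^2-1)$ are admissible in $\overline{B_1}$ with $\sigma_2>\eps^2$. By Theorem \ref{thm:dir}, there is an $\eps$-solution $u$ on $B_1$ with boundary values $L_2\sqrt{x_1^2+\delta^2}$. This last function has $\sigma_2=0$, so the comparison principle gives
\begin{equation}\label{eq:sand}
L_2|x_1|-M\eps\le u\le L_2\sqrt{x_1^2+\delta^2}.
\end{equation}
By Lemma \ref{lem:kor}, these solutions form a degenerating sequence with limit $L_2|x_1|$, along any sequence $\eps\to0$. By Proposition \ref{prop:wedge}, $|Du|\le L$ in $B_{1-\varrho}$ for small $\eps$.

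\smallskip
\emph{Step 2. A barrier at the edge.}
Since $b_1<j_n$, there is a smooth positive function $\eta$ on the closed unit ball of $\R^{n-1}$ with $\Delta\eta=-b_1^2\eta$. For $|p|\le L_1$ put
\[
U(p,x')=\delta\,\eta(x')\cosh\Big(\frac{b\arctan p}\eps\Big).
\]
Then
\[
U_{pp}=(1+O(\eps))\frac{b^2U}{\eps^2(1+p^2)^2}>0,\qquad|U_p(\pm L_1,x')|\ge\frac c\eps .
\]
So on the slab $|x_1|\le\sqrt\eps$, the equation $x_1=U_p(p,x')$ determines $p\in(-L_1,L_1)$. There we define $\underline u=px_1-U$. On the slab we have $U\le C(\delta+\eps|x_1|)\le C\eps^{3/2}$, and
\[
D\underline u=(p,-D'U),\qquad D^2\underline u=\frac{\zeta\otimes\zeta}{U_{pp}}-D'^2U,\qquad\zeta=(1,-D'U_p)=e_1+O(\sqrt\eps).
\]
Here $D'U$ and $D'^2U$ are $O(U)$. The operator $\sigma_2$ is quadratic in the Hessian and vanishes on matrices of rank one. Therefore
\[
\sigma_2(\kappa[\underline u])=\frac{-\Delta_{x'}U+O(\sqrt\eps)\,U}{(1+p^2)^2U_{pp}}+O(U^2)=\Big(\frac{b_1^2}{b^2}+o(1)\Big)\eps^2>\eps^2 .
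\]
The mean curvature of $\underline u$ is positive, because $UU_{pp}=O(\eps)$. Thus $\underline u$ is an admissible strict subsolution.

On the boundary of $B_1\cap\{|x_1|<\sqrt\eps\}$ we have $\underline u\le L_1|x_1|\le u$, by \eqref{eq:sand} and the boundary condition. Hence $u\ge\underline u$ inside. Together with \eqref{eq:sand}, this gives
\[
|u(0,x')|\le C\delta\qquad\text{for }|x'|<1 .
\]

\smallskip
\emph{Step 3. A point of large curvature.}
For a large fixed $C_1$, the function $u(0,x')-C_1\delta|x'|^2$ has an interior maximum on $\{|x'|\le\varrho\}$. At the corresponding point $x_*$ we have $D'^2u\le2C_1\delta I$. Let $e$ be the unit tangent vector at $x_*$ that is orthogonal to the slice $\{x_1=0\}$. Then $F(e,e)$ is the trace of $A$ over the slice, so $F(e,e)\le C\delta$. Lemma \ref{lem:alg} gives $H(x_*)\ge c\eps^2/\delta$.

Restrict $u$ to $B_{1-2\varrho}(x_*)$ and rescale it to a solution of \eqref{eq:main}. This shows that
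\[
\mathcal K_n\big((1-2\varrho)\eps,L\big)\ge c\,\eps\exp\Big(\frac{b\arctan L_1}\eps\Big)
\]
for all small $\eps$. Hence $\liminf_{r\to0}r\log\mathcal K_n(r,L)\ge(1-2\varrho)\,b\arctan L_1$. Letting $\varrho\to0$, $b\to j_n$ and $L_1\to L$ completes the proof.
\end{proof}

\end{document}
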